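\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sampling Undirected Eulerian Tours in \(\widetilde O(m)\) Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a nearly uniform Eulerian tour of any undirected Eulerian
multigraph with \(m\) edges can be generated in \(\widetilde O(m)\) time, which
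is optimal up to logarithmic factors. A polynomial-time sampler was found only
recently, through matroid intersection, and its exponent is large. Our bound
also holds for decompositions into closed trails with any weight
\(q\in[0,1]\) per trail. It yields an \(\widetilde O(m^2/\eps^2)\)-time
approximation scheme for the number of tours.

The sampler runs a version of the flip--repair walk that Anari introduced for
directed tours. His analysis uses Pfaffians, which are not available for
undirected graphs. In their place we use an identity showing that a discrete
derivative lowers the energy of the walk by a fixed amount. This gives a
log-Sobolev inequality whose constant does not depend on the dimension. We
then implement each repair in polylogarithmic time, using a parity argument
that pairs up the possible repairs.
\end{abstract}

\section{Introduction}

Let \(G=(V,E)\) be a connected undirected multigraph with \(m\ge1\) edges in
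which every degree is even. We regard each edge, including each loop, as two
distinguishable half-edges. A \emph{transition system} \(\tau\) pairs up the
half-edges at every vertex. Following edges and pairs alternately decomposes
\(E\) into closed trails, called \emph{circuits}, and we write \(c(\tau)\) for
their number. The Eulerian tours of \(G\), up to rotation and reversal, are the
transition systems with \(c(\tau)=1\). For \(0\le q\le1\), with \(0^0=1\), put
\[
  Z_G(q)=\sum_\tau q^{c(\tau)-1},
  \qquad
  \mu_{G,q}(\tau)=\frac{q^{c(\tau)-1}}{Z_G(q)}.
\]
Thus \(Z_G(0)\) counts the tours and \(\mu_{G,0}\) is uniform on them. Up to a
factor \(q\), the function \(Z_G\) is the circuit partition polynomial, and
\(\mu_{G,q}\) is the loop model on \(G\) with loop weight \(q\).

One tour can be found in linear time. Finding a random one has been much
harder. Directed tours are counted by a determinant, whereas counting
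undirected tours is \#P-complete \cite{BW05}, even in planar \(4\)-regular
graphs \cite{GS12}. Whether they can be sampled in polynomial time was a
long-standing question \cite{TV01,GS12}. Chen and Liu \cite{CL26} recently
answered it by a reduction to counting the common bases of two matroids. Their
counting algorithm, which they did not try to optimize, takes time
\(\widetilde O(N^{13}/\eps^2)\) on a ground set of size \(N\).

This paper determines the complexity of the sampling problem up to logarithmic
factors. We start from the \emph{flip--repair} move, with which Anari
\cite{Ana26} sampled directed tours in \(\widetilde O(m^{3/2})\) time. The move
changes one transition, which may break the tour into two circuits, and then
rejoins the circuits at a uniformly random vertex where they meet. The move
makes sense in undirected graphs. To use it there we need a mixing proof that
does not rely on determinants, and a faster way to choose the repair.

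\begin{theorem}[Main theorem]\label{thm:main}
There is a randomized algorithm that, given a connected Eulerian multigraph
\(G\) with \(m\) edges, \(q\in[0,1]\) and \(0<\eps<1\), outputs a transition
system whose law is within \(\eps\) of \(\mu_{G,q}\) in total variation
distance. It runs in worst-case time
\[
  O\bigl(m\polylog(m/\eps)\bigr),
\]
uniformly in \(q\). For \(q=0\), the output is always an Eulerian tour.
\end{theorem}

\begin{corollary}[Approximate counting]\label{cor:count}
For every \(q\in[0,1]\), one can estimate \(Z_G(q)\) within a factor
\(1\pm\eps\), with probability at least \(3/4\), in time
\(O(m^2\eps^{-2}\polylog(m/\eps))\). In particular, this holds for the number
of Eulerian tours.
\end{corollary}

The power of the logarithm is a large absolute constant, and we have not tried
to reduce it.

Most of the work concerns the following special case. A \emph{switch graph} is
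a connected \(4\)-regular multigraph \(H\) on \([n]\) in which one of the three
pairings is forbidden at each vertex. The permitted transition systems are
indexed by \(x\in\bits^n\). For a switch graph, \(Z_H(q)\) and \(\mu_{H,q}\) are
defined as above using only the permitted systems.

\begin{theorem}[Switch-graph sampler]\label{thm:switch}
Given a switch graph \(H\) with \(n\) vertices, \(q\in[0,1]\) and \(0<\eps<1\),
one can sample within total variation distance \(\eps\) of \(\mu_{H,q}\) in
worst-case time \(O(n\polylog(n/\eps))\). For \(q=0\), the output always has
one circuit.
\end{theorem}

\paragraph{Degree four.}
The one-circuit states of a switch graph are the A-trails of a \(4\)-regular
map \cite{GS12}, and correspond to the spanning quasi-trees of a ribbon graph
\cite{Whi26}. The degree-two digraphs of \cite{Ana26} give switch graphs in
which every flip changes the number of circuits. In general a flip can also
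reverse part of a circuit. Counting A-trails is \#P-hard \cite{GS12}, so one
cannot expect a principal-minor formula as in the directed case.

We use a weaker property. For \(\nu:\bits^n\to\mathbb Z\) and
\(I\subseteq[n]\), define
\[
  \nu_I(x)=\min\{\nu(y): y_j=x_j\text{ for all }j\notin I\},
  \qquad
  \rho_x(I)=\nu(x)-\nu_I(x).
\]
Call \(\nu\) \emph{locally matroidal} if \(\rho_x\) is the rank function of a
matroid on \([n]\) for every \(x\). The number of circuits of a switch graph has
this property.

\paragraph{Mixing.}
Fix \(0<q\le1\). The \emph{flip--repair walk} of \(\nu\) is the continuous-time
chain on \(\bits^n\) in which coordinate \(i\) flips at rate \(1/q\) if this
lowers \(\nu\), and at rate \(1\) otherwise. For very small \(q\), a flip that
breaks a tour is followed almost at once by a uniformly chosen repair, which is
the move of \cite{Ana26}.

\begin{theorem}[Locally matroidal flip--repair mixing]\label{thm:mixing}
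Let \(n\ge1\), let \(\nu:\bits^n\to\mathbb Z\) be locally matroidal, and let
\(0<q\le1\). The flip--repair walk is reversible for \(\mu\propto q^\nu\) and
has spectral gap at least \(2\). Its Dirichlet form satisfies
\[
  \Ent_\mu(f^2)\le\Bigl(1+\tfrac12\log\tfrac2q\Bigr)\,\cE(f,f)
  \qquad\text{for every }f:\bits^n\to\mathbb R.
\]
Consequently, started at a minimizer of \(\nu\), the walk is within total
variation distance \(\eps\) of \(\mu\) at time
\[
  T=O\bigl(\log(2/q)\log(2n)+\log(1/\eps)\bigr).
\]
\end{theorem}

The dependence on \(q\) is logarithmic, so we can afford \(q\) of order
\(\eps/n\). At that value almost all the mass is on tours.

The central estimate of \cite{Ana26} is that the energy of the walk dominates a
number operator, so that each excitation costs a fixed amount. We keep this
principle, although we have no excitation basis. The derivative
\(\partial_if\) is a function on a cube of one dimension less, and that cube
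carries the flip--repair walk of \(\nu_{\{i\}}\). We show that passing from an
eigenfunction to its derivatives lowers the Rayleigh quotient by at least \(2\).
Applying the same inequality to an extremal function for the log-Sobolev
inequality proves Theorem~\ref{thm:mixing} by induction on \(n\).

\paragraph{Implementation and degree reduction.}
By time \(T\) the walk makes \(O(nT)\) jumps in expectation. The difficult step
is to choose a uniformly random vertex at which two different circuits meet.
The chord structure of \cite{Ana26} spends about \(\sqrt n\) time on this. A
parity sketch can find such a vertex quickly, but its answer is determined by
the sketch, so repeated answers are not fresh samples.

We instead maintain many pairings of the meeting vertices, each of which can be
evaluated locally. With these pairings and a rejection step, a uniform sample
from a random half of the meeting vertices can be turned into a uniform sample
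from all of them. Doing so on logarithmically many levels gives an exactly
uniform repair, outside a rare event. The answers then reveal nothing about the
random halves, which can therefore be reused throughout the walk.

Finally, a vertex of large degree is replaced by a switching network whose
outputs are joined in pairs. This is the gadget of Ge and \v Stefankovi\v c
\cite{GS12}, built here from the sparse networks of \cite{Ana26}.

\paragraph{Related work.}
Kotzig \cite{Kot68} introduced the reversal moves that connect Eulerian tours.
Tetali and Vempala \cite{TV01} studied the resulting chain on graphs of maximum
degree at most six. Exact algorithms are known for generalized series-parallel
graphs \cite{CCM12}. For general graphs, the closest earlier result is the
approximation scheme of Chen and Liu \cite[Corollaries C.7 and C.8]{CL26}. It
also allows arbitrary transition weights in \(4\)-regular graphs, which we do not
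treat. Another approximation scheme for common bases appears in \cite{OAI26}.
Nearly linear samplers based on local walks are known for spanning trees
\cite{ALOVV21} and, very recently, for matchings \cite{MY26}.

Our mixing proof belongs to the family of Bochner methods
\cite{BE85,BCDP06}, which have recently given spectral gaps for several
combinatorial chains \cite{GJM26,CL26}. The use of extremal functions for
log-Sobolev inequalities, and their combination with curvature, go back to
Rothaus \cite{Rot81,Rot86}. Salez and Youssef \cite{SY25} developed this approach
for Markov chains under a pointwise curvature condition. We have only an
integrated identity, and the induction takes the place of the pointwise
condition. Positivity comes from the parallel classes of a matroid, as in
\cite{ALOV24,BH20}. Miao and Yin \cite{MY26} give a different route from
spectral information to log-Sobolev inequalities with a logarithmic loss.

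\paragraph{Provenance.}
The flip--repair move, the number-operator principle and the pointwise
switching networks are from \cite{Ana26}. The matroid structure of circuit
partitions is classical. Our definition of a locally matroidal function is
modeled on Bouchet's multimatroids \cite{Bou97}, and touch graphs are discussed
in \cite{Tra15}. Storing tours in balanced trees is as in \cite{HK99}, combining
parity with nested subsamples is as in \cite{KKM13}, and correcting a sampler by
rejection is as in \cite{JVV86}. The counting corollary uses standard annealing
\cite{SVV09}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects notation and quoted facts.
Section~\ref{sec:touch} shows that circuit counts are locally matroidal, and
Section~\ref{sec:walk} proves the mixing theorem. Section~\ref{sec:ds} builds
the data structure and proves Theorem~\ref{thm:switch}.
Section~\ref{sec:gadget} deduces the main theorem. Section~\ref{sec:count}
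treats counting and states a conjecture.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Switch graphs.}
At each vertex \(j\) of a switch graph, fix one pair \(\{a_j,b_j\}\) of the
forbidden pairing and call it the \emph{chord} \(j\). In either permitted
pairing, each of the two pairs contains exactly one of \(a_j,b_j\). We write
\(x^j\) for \(x\) with coordinate \(j\) flipped, and put
\[
  K(x)=\{j\in[n]: a_j\text{ and }b_j\text{ lie on different circuits of }x\}.
\]
A state with one circuit is called a tour.

\paragraph{Entropy and Dirichlet forms.}
Let \(-L\) be the generator of an irreducible continuous-time chain on a finite
set with at least two points, reversible for \(\mu\). Write
\[
  \cE(f,g)=\E_\mu[g\,Lf],
  \qquad
  \Ent_\mu(f^2)=\E_\mu\Bigl[f^2\log\frac{f^2}{\E_\mu f^2}\Bigr].
\]
The spectral gap \(\lambda\) and the log-Sobolev constant \(\alpha\) are the
largest numbers with \(\lambda\Var_\mu(f)\le\cE(f,f)\) and
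\(\alpha\Ent_\mu(f^2)\le\cE(f,f)\) for all \(f\). Jensen's inequality gives, for
every \(g\) and every positive \(\varphi\),
\begin{equation}\label{eq:entropy}
  \E_\mu[g^2\log\varphi]\le\Ent_\mu(g^2)+\E_\mu[g^2]\log\E_\mu\varphi .
\end{equation}
We quote two standard facts. They are usually stated for \(L=I-P\) with \(P\) a
Markov kernel, and rescaling time gives the forms below.

\begin{fact}[Extremal functions {\cite[Theorem 2.2.3]{SC97}}]\label{fact:extremal}
We have \(\alpha>0\). Either \(\alpha=\lambda/2\), or there is a positive
nonconstant \(f\) with \(\E_\mu f^2=1\) and \(Lf=\alpha f\log f^2\).
\end{fact}

\begin{fact}[Mixing {\cite[Theorem 3.7]{DSC96}}]\label{fact:mix}
There is an absolute constant \(C\) such that the chain started at \(x\) is
within total variation distance \(\eps\) of \(\mu\) at every time
\[
  t\ge C\Bigl(\frac1\alpha\log\log\frac{e^2}{\mu(x)}
  +\frac1\lambda\log\frac1\eps\Bigr).
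\]
\end{fact}

\paragraph{Matroids.}
Let \(\rho\) be a matroid rank function. We omit braces around small sets. If
\(\rho(i)=0\), then \(\rho(ij)=\rho(j)\) for all \(j\). The elements of rank one
are partitioned into \emph{parallel classes}, with \(\rho(ij)=1\) within a class
and \(\rho(ij)=2\) across classes. The \emph{contraction} of \(k\) is the matroid
on the other elements with rank function \(\rho(I\cup\{k\})-\rho(k)\).

\paragraph{Computation and balanced trees.}
Arithmetic operations, logarithms and exponentials, and draws of uniform,
Bernoulli and exponential random variables have unit cost. We write
\(\polylog(z)\) for \(\log^{O(1)}(2z)\).

A sequence is stored at the leaves of an AVL tree with parent pointers and lazy
reversal flags. On \(O(n)\) items the height is \(O(\log n)\). Splitting next to
a given item, concatenating and reversing are deterministic and take
\(O(\log n)\) worst-case time. Apart from reordering children, each operation
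consists of \(O(\log n)\) \emph{elementary steps}. An elementary step either
creates a common parent for two roots or deletes a root that is not a leaf.

\section{Circuit Counts as Locally Matroidal Functions}\label{sec:touch}

Fix a switch graph \(H\) on \([n]\), and put \(\nu(x)=c(x)-1\).

Flipping \(j\) removes the two pairs at \(j\), which leaves two open trails, and
then reconnects their four ends. If \(j\in K(x)\), the old pairs closed each
trail on itself. The new pairs must then join the trails to each other, so the
two circuits merge. If \(j\notin K(x)\), the flip either splits the circuit
through \(j\) or reverses one of the two trails.

The \emph{touch graph} of \(x\) has one node for each circuit of \(x\). For each
\(j\in[n]\) it has an edge joining the circuits of \(a_j\) and \(b_j\). It is
connected because \(H\) is, and its non-loop edges form the set \(K(x)\). In
particular, \(c(x)\le n+1\).

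\begin{lemma}[Touch-graph representation]\label{lem:touch}
For every \(x\), the function \(\rho_x\) is the rank function of the graphic
matroid of the touch graph of \(x\). Hence \(\nu\) is locally matroidal.
Flipping the edges of any spanning tree of the touch graph turns \(x\) into a
tour.
\end{lemma}

\begin{proof}
Let \(k\) be the number of components of the spanning subgraph of the touch graph
with edge set \(I\). Group the half-edges of \(H\) according to the component
containing their circuit. At a vertex of \(I\), all four half-edges are in one
group. So a state \(y\) that agrees with \(x\) outside \(I\) never pairs
half-edges of different groups, and \(c(y)\ge k\).

Conversely, flip the edges of a maximal forest in \(I\) one at a time. At each
stage the circuits correspond to the components of the edges flipped so far, so
the next flip merges two circuits. We end with \(k\) circuits. Therefore
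\(\rho_x(I)=c(x)-k\), which is the graphic rank of \(I\). The last assertion is
the case \(I=[n]\).
\end{proof}

Thus \(\min\nu=0\), and a tour can be found in linear time.

\begin{lemma}[Small loop weight]\label{lem:small}
For \(0\le q\le1\),
\[
  Z_H(0)\le Z_H(q)\le(1+q)^nZ_H(0),
  \qquad
  \|\mu_{H,q}-\mu_{H,0}\|_\TV\le nq.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:touch}, every \(x\) is at Hamming distance exactly \(\nu(x)\)
from some tour. Hence
\[
  Z_H(q)\le\sum_{y\text{ a tour}}\ \sum_xq^{\|x-y\|_1}=(1+q)^nZ_H(0).
\]
The lower bound is clear. Since \(\mu_{H,0}\) is \(\mu_{H,q}\) conditioned on
being a tour, the distance is \(1-Z_H(0)/Z_H(q)\le1-(1+q)^{-n}\le nq\).
\end{proof}

\section{The Locally Matroidal Flip--Repair Walk}\label{sec:walk}

In this section \(\nu\) is any locally matroidal function and \(0<q\le1\) is
fixed. It is convenient to leave measures unnormalized. Put
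\[
  \ip fg_\nu=\sum_xq^{\nu(x)}f(x)g(x),
  \qquad
  \|f\|_\nu^2=\ip ff_\nu,
  \qquad
  Z_\nu=\ip11_\nu .
\]
Flipping \(i\) lowers \(\nu\) exactly when \(\rho_x(i)=1\). So the walk has
generator \(-L_\nu\), where
\[
  L_\nu f(x)=\sum_{i=1}^nq^{-\rho_x(i)}D_if(x),
  \qquad
  D_if(x)=f(x)-f(x^i).
\]
All flip rates are positive, so the walk is irreducible. Write
\(\cE_\nu(f,g)=\ip{L_\nu f}g_\nu\) and \(\Ent_\nu=Z_\nu\Ent_\mu\). Both are
\(Z_\nu\) times their normalized versions, so the constants \(\lambda\) and
\(\alpha\) are unchanged.

\subsection{Derivatives}

The function \(\nu_i=\nu_{\{i\}}\) does not depend on \(x_i\), and we also view
it as a function on \(\bits^{[n]\setminus\{i\}}\). For \(\sigma\) in this smaller
cube, let \((\sigma,0)\) and \((\sigma,1)\) be its two extensions, and put
\[
  \partial_if(\sigma)=f(\sigma,1)-f(\sigma,0).
\]

\begin{lemma}[Derivative representation]\label{lem:derivative}
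Each \(\nu_i\) is locally matroidal on \(\bits^{[n]\setminus\{i\}}\), and
\[
  \cE_\nu(f,g)=\sum_{i=1}^n\ip{\partial_if}{\partial_ig}_{\nu_i}.
\]
In particular, the walk is reversible for \(\mu\propto q^\nu\).
\end{lemma}

\begin{proof}
Let \(x\) extend \(\sigma\), and let \(I\subseteq[n]\setminus\{i\}\). Since
\((\nu_i)_I=\nu_{I\cup\{i\}}\),
\[
  \nu_i(\sigma)-(\nu_i)_I(\sigma)=\rho_x(I\cup\{i\})-\rho_x(i).
\]
This is the rank function of a contraction.

Next, \(\nu(x)-\rho_x(i)=\nu_i(x)\), so
\(\cE_\nu(f,g)=\sum_i\sum_xq^{\nu_i(x)}D_if(x)g(x)\). For fixed \(i\), the two
extensions of \(\sigma\) together contribute
\(q^{\nu_i(\sigma)}\partial_if(\sigma)\partial_ig(\sigma)\).
\end{proof}

\subsection{The Lowering Identity}

Let \(\mathcal P(x)\) be the set of parallel classes of \(\rho_x\). In a switch
graph, a class consists of the vertices at which two given circuits meet.

\begin{lemma}[Lowering identity]\label{lem:lowering}
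For every \(f\),
\[
\begin{aligned}
  \|L_\nu f\|_\nu^2
  ={}&2\,\cE_\nu(f,f)+\sum_{i=1}^n\cE_{\nu_i}(\partial_if,\partial_if)\\
  &+(q^{-2}-q^{-1})\sum_xq^{\nu(x)}\sum_{P\in\mathcal P(x)}
  \Bigl(\sum_{i\in P}D_if(x)\Bigr)^2 .
\end{aligned}
\]
\end{lemma}

\begin{proof}
Expanding the square gives
\[
  \|L_\nu f\|_\nu^2
  =\sum_xq^{\nu(x)}\sum_{i,j}q^{-\rho_x(i)-\rho_x(j)}D_if(x)D_jf(x).
\]
We have \(\rho_x(ij)=\rho_x(i)+\rho_x(j)\) unless \(i\) and \(j\) lie in the same
parallel class, in which case the two sides are \(1\) and \(2\). This includes
the case \(i=j\). Therefore
\[
  q^{-\rho_x(i)-\rho_x(j)}
  =q^{-\rho_x(ij)}+(q^{-2}-q^{-1})\sum_{P\in\mathcal P(x)}\mathbf 1[i,j\in P].
\]
The second term produces the last sum in the lemma. The first produces
\begin{equation}\label{eq:flat-part}
  \sum_{i,j}\sum_xq^{\nu_{\{i,j\}}(x)}D_if(x)D_jf(x).
\end{equation}

The terms of \eqref{eq:flat-part} with \(i=j\) sum to
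\(2\sum_i\|\partial_if\|_{\nu_i}^2=2\cE_\nu(f,f)\). For \(i\ne j\), the weight
\(q^{\nu_{\{i,j\}}}\) is constant on each square obtained by varying \(x_i\) and
\(x_j\). If \(f\) takes the values \(a,b,c,d\) at the corners
\(00,10,01,11\), then the sum of \(D_if\,D_jf\) over the square is
\[
  (a-b)(a-c)+(b-a)(b-d)+(c-d)(c-a)+(d-c)(d-b)=(a-b-c+d)^2 .
\]
This is \((\partial_j\partial_if)^2\). So the terms with \(i\ne j\) sum to
\[
  \sum_i\sum_{j\ne i}\|\partial_j\partial_if\|_{\nu_{\{i,j\}}}^2
  =\sum_i\cE_{\nu_i}(\partial_if,\partial_if),
\]
by Lemma~\ref{lem:derivative} applied to \(\nu_i\).
\end{proof}

Since \(q\le1\), the last term of the identity is nonnegative, and
\begin{equation}\label{eq:lowering}
  \|L_\nu f\|_\nu^2\ge2\,\cE_\nu(f,f)+\sum_i\cE_{\nu_i}(\partial_if,\partial_if).
\end{equation}
If \(L_\nu f=\kappa f\) with \(\kappa>0\), the left side is
\(\kappa\,\cE_\nu(f,f)\), and we obtain
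\[
  0\le\sum_i\cE_{\nu_i}(\partial_if,\partial_if)
  \le(\kappa-2)\sum_i\|\partial_if\|_{\nu_i}^2 .
\]
This is the sense in which a derivative removes one excitation. The last sum is
positive, so \(\kappa\ge2\). Thus the spectral gap is at least \(2\).

\subsection{The Log-Sobolev Bound}

\begin{lemma}[Entropy of derivatives]\label{lem:ent-derivative}
Let \(f>0\) satisfy \(\|f\|_\nu^2=Z_\nu\). Then
\[
  \cE_\nu(f,f\log f^2)
  \le\sum_i\Ent_{\nu_i}\bigl((\partial_if)^2\bigr)
  +\Bigl(2+\log\frac2q\Bigr)\cE_\nu(f,f).
\]
\end{lemma}

\begin{proof}
Put \(\varphi_i(\sigma)=\max\{f(\sigma,0)^2,f(\sigma,1)^2\}\). The derivative of
\(t\log t^2\) is the increasing function \(2+\log t^2\). So the mean value theorem
gives, pointwise,
\begin{equation}\label{eq:mvt}
  \partial_if\cdot\partial_i(f\log f^2)\le(\partial_if)^2(2+\log\varphi_i).
\end{equation}
Since \(\nu-1\le\nu_i\le\nu\), we have
\[
  \ip{\varphi_i}1_{\nu_i}\le\sum_xq^{\nu_i(x)}f(x)^2\le\frac{Z_\nu}q,
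  \qquad
  Z_{\nu_i}=\frac12\sum_xq^{\nu_i(x)}\ge\frac{Z_\nu}2 .
\]
Hence \(\varphi_i\) has mean at most \(2/q\) under the probability measure
proportional to \(q^{\nu_i}\). By \eqref{eq:entropy},
\[
  \ip{(\partial_if)^2}{\log\varphi_i}_{\nu_i}
  \le\Ent_{\nu_i}\bigl((\partial_if)^2\bigr)
  +\|\partial_if\|_{\nu_i}^2\log\frac2q .
\]
Combine this with \eqref{eq:mvt}, sum over \(i\), and apply
Lemma~\ref{lem:derivative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Reversibility and the gap were shown above. Put
\[
  \alpha_0=\frac2{2+\log(2/q)}<1.
\]
We prove by induction on \(n\) that \(\alpha_0\Ent_\nu(f^2)\le\cE_\nu(f,f)\) for
all locally matroidal \(\nu\) and all real \(f\). For \(n=0\), both sides vanish.

Let \(n\ge1\), and suppose that the log-Sobolev constant \(\alpha\) of \(\nu\) is
less than \(\alpha_0\). Then \(\alpha<1\le\lambda/2\). By
Fact~\ref{fact:extremal}, there is a positive nonconstant \(f\) with
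\(\|f\|_\nu^2=Z_\nu\) and \(L_\nu f=\alpha f\log f^2\). Using
Lemma~\ref{lem:ent-derivative} and then the induction hypothesis for each
\(\nu_i\), we get
\[
\begin{aligned}
  \|L_\nu f\|_\nu^2
  =\alpha\,\cE_\nu(f,f\log f^2)
  &\le\alpha\sum_i\Ent_{\nu_i}\bigl((\partial_if)^2\bigr)
  +\frac{2\alpha}{\alpha_0}\cE_\nu(f,f)\\
  &\le\sum_i\cE_{\nu_i}(\partial_if,\partial_if)
  +\frac{2\alpha}{\alpha_0}\cE_\nu(f,f).
\end{aligned}
\]
As \(\cE_\nu(f,f)>0\) and \(\alpha<\alpha_0\), this contradicts
\eqref{eq:lowering}.

Finally, a minimizer \(x\) of \(\nu\) has \(\mu(x)\ge2^{-n}\). The bound on \(T\)
follows from Fact~\ref{fact:mix}.
\end{proof}

\section{Implementing the Degree-Four Chain}\label{sec:ds}

To simulate the walk we must sample from \(K(x)\) while \(x\) changes. We first
solve a version of this problem with only two sides.

Call the \(4n\) half-edges \emph{letters}. They are arranged in words, and each
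letter occurs exactly once. An \emph{update} splits a word, concatenates two
words, or reverses a word. A \emph{query} may be made when there are at most two
words. The \emph{crossing set} \(K\) then consists of the chords \(j\) whose
letters \(a_j,b_j\) lie in different words.

\begin{theorem}[Crossing sampler]\label{thm:crossing}
Let \(0<\delta<1\). There is a data structure with preprocessing time
\(O(n\polylog(n/\delta))\) that supports updates, queries and randomized
\emph{trials} in worst-case time \(O(\polylog(n/\delta))\). Its state is determined
by the initial words, the updates and a random seed chosen at the start.
Queries and trials do not change this state.

For each fixed sequence of updates followed by a query, the following holds with
probability at least \(1-\delta\) over the seed. The query returns a number
\(W\) with \(|K|\le W\le2|K|\). If \(K\ne\varnothing\), then given the seed, each
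trial independently returns each element of \(K\) with probability exactly
\(1/W\), and otherwise fails.
\end{theorem}

\subsection{Pairing the Crossing Chords}

We use the following \emph{tree pairing} twice. Take a rooted binary tree with
some marked leaves. Call a node \emph{odd} if its subtree has an odd number of
marked leaves. An odd internal node has exactly one odd child. Descending through
odd children from an odd node therefore ends at a marked leaf, the \emph{spare}
of that node. At every node with two odd children, pair their spares.

A marked leaf is the spare of each node on its path to the root until that path
first meets an odd sibling. So every marked leaf is paired exactly once, except
for the spare of an odd root. To find its partner, climb to the first odd
sibling and descend to the spare of that sibling. The number of parity tests
needed is linear in the height. The pairing does not depend on the order of
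children.

\begin{lemma}[Partner oracle]\label{lem:partner}
Fix a set \(S\) of chords. There is a deterministic structure of size \(O(n)\),
with update time \(O(\log^2(2n))\), that defines at each query an involution of
\(K\cap S\) with at most one fixed point. Evaluating the involution, or finding
its fixed point if there is one, takes \(O(\log^2(2n))\) time.
\end{lemma}

\begin{proof}
Store the words in balanced trees, mark the letters of the chords in \(S\), and
apply the tree pairing. Call the resulting pairs of letters \emph{links}. Each
node stores its spare, if it has one. An elementary step creates or destroys at
most one link, and a reversal changes none. So an update changes \(O(\log n)\)
links. The two letters of a link always lie in the same word.

Each marked letter lies in one chord and at most one link. The chords of \(S\)
and the links therefore form disjoint alternating cycles and paths. A path begins
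and ends with a chord, and its end letters are spares of roots. Store each
component as a sequence of oriented chords in a second balanced tree. A cycle is
opened at one of its links and flagged as closed. Each node of such a tree
represents a subpath and stores the two end letters of that subpath.

Adding a link either closes a path or concatenates two paths, after reversing
them as needed. Deleting a link splits a path or opens a cycle. Opening a cycle
clears its flag and needs at most one split and one concatenation. Each change
of a link thus costs \(O(\log n)\), which gives the update time.

At a query, regard the chords of \(K\cap S\) as the marked leaves of the second
trees, and let the involution be their tree pairing. We do not store these marks.
Along a subpath, the word changes exactly when we traverse a chord of \(K\). So a
node is odd exactly when its two end letters lie in different words. This can be
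tested in \(O(\log n)\) time by climbing from the two letters to their roots.
Hence a partner is found in \(O(\log^2n)\) time.

The root of a cycle is even, because its end letters are linked. There are at
most two words, hence at most two root spares and at most one path. Only the
spare chord of this path can be unpaired. We make it a fixed point, and find it
by descending from the root of the path's tree.
\end{proof}

\subsection{Sampling a Crossing Chord}

Set
\[
  h=\lceil\log_2(2n/\delta)\rceil,
  \qquad
  \theta=\frac1{8h},
\]
and let \(p\) be the least prime with \(p\ge128h^3\log(4nh/\delta)\). Then
\(p=O(\polylog(n/\delta))\). For a chord \(j\in[n]\), let \(Q_j\) be the polynomial
over \(\mathbb F_p\) whose coefficients are the \(h\) binary digits of \(j\). The
polynomials of two different chords agree at fewer than \(h\) points.

The seed is a chain of sets
\[
  [n]=R_0\supseteq R_1\supseteq\dots\supseteq R_h,
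\]
where each element of \(R_\ell\) is kept in \(R_{\ell+1}\) independently with
probability \(1/2\). For each \(0\le\ell<h\) and \(t,u\in\mathbb F_p\), maintain a
partner oracle for the set
\[
  \{j\in R_\ell:Q_j(t)=u\}.
\]
There are \(hp^2\) oracles, so an update takes polylogarithmic time. They can be
initialized from single letters by \(O(n)\) concatenations.

At a query, put \(K_\ell=K\cap R_\ell\). For fixed \(\ell\) and \(t\), the \(p\)
oracles indexed by \(u\) together give an involution \(\iota_{\ell,t}\) of
\(K_\ell\) with at most \(p\) fixed points. Let \(X_\ell\) be the set of chords
fixed by \(\iota_{\ell,t}\) for some \(t\). Then \(|X_\ell|\le p^2\). For
\(j\in K_\ell\), put
\[
  d_\ell(j)=\bigl|\{t\in\mathbb F_p:\iota_{\ell,t}(j)\in R_{\ell+1}\}\bigr|.
\]
The set \(X_\ell\) and any single value \(d_\ell(j)\) can be computed in
polylogarithmic time. Call the query \emph{good} if \(R_h=\varnothing\) and
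\begin{equation}\label{eq:good}
  (1-\theta)\frac p2\le d_\ell(j)\le(1+\theta)\frac p2
  \qquad\text{for all }\ell<h\text{ and }j\in K_\ell\setminus X_\ell .
\end{equation}

\begin{lemma}[Balanced partners]\label{lem:good}
For a fixed sequence of updates, the query is good with probability at least
\(1-\delta\).
\end{lemma}

\begin{proof}
First, \(\Pr[R_h\ne\varnothing]\le n2^{-h}\le\delta/2\). Now condition on
\(R_\ell\). This fixes \(K_\ell\), the involutions \(\iota_{\ell,t}\) and the set
\(X_\ell\). For \(j\in K_\ell\setminus X_\ell\), let \(w_k\) be the number of \(t\)
with \(\iota_{\ell,t}(j)=k\). Then \(w_j=0\) and \(\sum_kw_k=p\). Also \(w_k<h\),
because \(\iota_{\ell,t}(j)=k\) implies \(Q_j(t)=Q_k(t)\). Hence
\(\sum_kw_k^2\le hp\).

Since \(d_\ell(j)=\sum_kw_k\mathbf 1[k\in R_{\ell+1}]\), Hoeffding's inequality
gives
\[
  \Pr\Bigl[\Bigl|d_\ell(j)-\frac p2\Bigr|>\frac{\theta p}2\Bigr]
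  \le2\exp\Bigl(-\frac{\theta^2p}{2h}\Bigr)
  =2\exp\Bigl(-\frac p{128h^3}\Bigr)\le\frac\delta{2nh}.
\]
Take a union bound over \(j\) and \(\ell\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
We describe the query and the trials, and verify them when the query is good.

\emph{The query.} By \eqref{eq:good}, every chord of \(K_\ell\setminus X_\ell\) has
a partner in \(K_{\ell+1}\). So
\[
  K_\ell=X_\ell\cup\bigcup_{t\in\mathbb F_p}\iota_{\ell,t}(K_{\ell+1}).
\]
Starting from \(K_h=\varnothing\), use this formula to list
\(K_{h-1},K_{h-2},\dots\). Stop at the first level \(s\) for which \(s=0\) or
\(|K_s|>p^2/\theta\). Every list has size at most \(p^2+p^3/\theta\), so this takes
polylogarithmic time. If \(K_s\) is empty, then \(s=0\) and we return \(W=0\).
Otherwise define
\[
  W_s=|K_s|,
  \qquad
  W_\ell=\frac{2W_{\ell+1}}{(1-\theta)^2}\quad(0\le\ell<s),
\]
and return \(W=W_0\).

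\emph{The trials.} We define procedures \(A_\ell\) that return each element of
\(K_\ell\) with probability exactly \(1/W_\ell\), and otherwise fail. Procedure
\(A_s\) returns a uniform element of the list \(K_s\). For \(\ell<s\), procedure
\(A_\ell\) takes at most one of the following two branches.
\begin{enumerate}
\item With probability \(|X_\ell|/W_\ell\), return a uniform element of \(X_\ell\).
\item With probability \(1-\theta\), call \(A_{\ell+1}\). If it returns \(k\),
choose \(t\in\mathbb F_p\) uniformly and put \(j=\iota_{\ell,t}(k)\). If
\(j\notin X_\ell\), return \(j\) with probability \((1-\theta)p/(2d_\ell(j))\).
\end{enumerate}
In every other case it fails. The branch probabilities sum to at most one, since
\(W_\ell\ge W_s>p^2/\theta\). The acceptance probability is at most one by
\eqref{eq:good}.

A chord of \(X_\ell\) can be returned only by the first branch, and so has
probability \(1/W_\ell\). For \(j\in K_\ell\setminus X_\ell\), exactly
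\(d_\ell(j)\) pairs \((k,t)\in K_{\ell+1}\times\mathbb F_p\) satisfy
\(\iota_{\ell,t}(k)=j\), because each \(\iota_{\ell,t}\) is an involution. So
\(j\) is returned with probability
\[
  (1-\theta)\cdot\frac{d_\ell(j)}{pW_{\ell+1}}\cdot
  \frac{(1-\theta)p}{2d_\ell(j)}=\frac1{W_\ell}.
\]
A trial is one call of \(A_0\). It makes at most \(h\) nested calls and takes
polylogarithmic time.

\emph{The value of \(W\).} A trial succeeds with probability \(|K|/W\), so
\(W\ge|K|\). For \(\ell<s\), counting the pairs \((k,t)\) gives
\[
  p|K_{\ell+1}|=\sum_{j\in K_\ell}d_\ell(j)
  \le(1+\theta)\frac p2|K_\ell|+p|X_\ell| .
\]
Here \(|X_\ell|\le p^2<\theta|K_s|\le\theta|K_{\ell+1}|\). Therefore
\[
  |K_\ell|\ge2\,\frac{1-\theta}{1+\theta}\,|K_{\ell+1}|
  \ge2(1-\theta)^2|K_{\ell+1}|,
  \qquad
  \frac{|K_\ell|}{W_\ell}\ge(1-\theta)^4\frac{|K_{\ell+1}|}{W_{\ell+1}}.
\]
It follows that \(|K|/W\ge(1-\theta)^{4h}\ge1-4h\theta=1/2\).

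If the query is not good, we run the same procedures and let a trial fail whenever
an acceptance probability is undefined or exceeds one. The time bounds still
hold. Lemma~\ref{lem:good} completes the proof.
\end{proof}

\subsection{Circuit Update and Simulation}

A state may have many circuits. We reduce to the case of two sides by giving the
circuits binary labels. Put \(g=\lceil\log_2(n+1)\rceil\).

\begin{lemma}[Repair sampler]\label{lem:repair}
After \(O(n\polylog(n/\delta))\) preprocessing, a state \(x\) of a switch graph can
be maintained under flips, queries and trials in worst-case time
\(O(\polylog(n/\delta))\) each. The structure is determined by the initial state,
the sequence of flips and a random seed. After any fixed sequence of flips, the
following holds with probability at least \(1-g\delta\) over the seed. The query
returns \(W\) with \(|K(x)|\le W\le2g|K(x)|\), and each trial returns each element
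of \(K(x)\) with probability exactly \(1/W\), and otherwise fails.
\end{lemma}

\begin{proof}
Write each circuit as the word of its half-edges in order of traversal, opened at
an arbitrary place. Keep these words in balanced trees, so that the circuit of a
letter and its end letters can be found in \(O(\log n)\) time. There are at most
\(n+1\) circuits. Give them distinct labels in \(\bits^g\), taken from a free list.

For each \(r\in[g]\), keep a copy of the structure of
Theorem~\ref{thm:crossing}. In that copy, one word is the concatenation of the
circuits whose label has \(r\)th bit \(0\), and the other is the concatenation of
the remaining circuits. To flip \(j\), extract the one or two circuits through
\(j\) and cut them at the two pairs at \(j\). Reassemble the at most four pieces,
with reversals where needed. Then label the resulting circuits and append them to
the proper words. This takes \(O(1)\) updates in each copy.

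Let \(K^{(r)}\) and \(W^{(r)}\) be the crossing set and the query value of copy
\(r\). With probability at least \(1-g\delta\), the guarantee of
Theorem~\ref{thm:crossing} holds in all copies. The labels are distinct, so
\(K(x)=\bigcup_rK^{(r)}\). Hence \(W=\sum_rW^{(r)}\) satisfies the stated bounds.
For a trial, choose \(r\) with probability \(W^{(r)}/W\) and run a trial of copy
\(r\). If it returns \(j\), keep \(j\) only when \(r\) is the first bit at which the
labels of the circuits of \(a_j\) and \(b_j\) differ. Each \(j\in K(x)\) is kept for
exactly one \(r\), and so has probability \(1/W\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Put \(q'=\max\{q,\eps/(8n)\}\). By Lemma~\ref{lem:small}, the measures
\(\mu_{H,q}\) and \(\mu_{H,q'}\) are within distance \(\eps/4\). Find a tour \(x_0\)
by Lemma~\ref{lem:touch}. By Theorem~\ref{thm:mixing}, the walk with parameter
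\(q'\) started at \(x_0\) is within \(\eps/8\) of \(\mu_{H,q'}\) at a time
\(T=O(\log^2(2n/\eps))\). Set
\[
  N=\Bigl\lceil2nT+\log\frac8\eps\Bigr\rceil,
  \qquad
  \delta=\frac\eps{8g(2N+1)},
  \qquad
  M=\Bigl\lceil2g\log\frac{8(2N+1)}\eps\Bigr\rceil,
  \qquad
  \gamma=\frac1{q'}-1 .
\]

\emph{The algorithm.} Maintain the state with Lemma~\ref{lem:repair}, and make a
query on entering each state. If the query value is \(W\), advance the clock by an
exponential time of rate \(n+\gamma W\). With probability \(n/(n+\gamma W)\), flip a
uniformly random vertex, and call this a \emph{free flip}. Otherwise run a trial,
and flip the vertex it returns, if any. Repeat, and output the state at time \(T\).

Abort and output \(x_0\) if there are more than \(N\) free flips, or if \(M\) trials
fail during one stay in a state. Each successful trial lowers \(\nu\) by one, each
free flip raises it by at most one, and \(\nu(x_0)=0=\min\nu\). So there are at
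most as many successful trials as free flips, and at most \(2N+1\) stays before an
abort. The running time is therefore \(O(n\polylog(n/\eps))\).

\emph{Independence from the seed.} Call a finite sequence of flips \emph{valid} for
a seed if the guarantee of Lemma~\ref{lem:repair} holds after it. Consider a
reference process that never aborts. It acts as the algorithm does until its
sequence of flips first becomes invalid. From then on it uses \(W=|K(x)|\) and
trials that return a uniform element of \(K(x)\).

For every value of the seed and every history, the reference process flips \(j\) at
rate
\[
  1+\gamma\,\mathbf 1[j\in K(x)].
\]
Indeed, trials occur at rate \(\gamma W\), and each returns a given \(j\in K(x)\)
with probability \(1/W\). So, conditionally on any seed, its trajectory is that of
the flip--repair walk. The trajectory is therefore independent of the seed. We may
fix it and apply Lemma~\ref{lem:repair} to each of its prefixes. The probability
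that a prefix with at most \(2N\) flips is invalid is at most
\((2N+1)g\delta=\eps/8\).

\emph{The error.} The number of free flips of the reference process by time \(T\) is
Poisson with mean \(nT\). It exceeds \(N\) with probability at most
\(e^{(e-1)nT-N}\le\eps/8\). Each of its trials succeeds with probability at least
\(1/(2g)\). So the probability of \(M\) failures in one of the first \(2N+1\) stays is
at most \((2N+1)e^{-M/(2g)}\le\eps/8\). Outside these three events, the algorithm
and the reference process have the same output. The total error is at most
\(\eps/4+\eps/8+3\eps/8<\eps\).

If \(q=0\), replace an output that is not a tour by \(x_0\). This map preserves
\(\mu_{H,0}\), so it cannot increase the distance.
\end{proof}

\section{A Degree-Reduction Gadget for Undirected Graphs}\label{sec:gadget}

A \emph{switching network} on \(D\) wires is a list of pairs of wires. The wires run
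from \(D\) inputs to \(D\) outputs, and each listed pair meets, in order, at a
switch. A switch either passes its two wires straight through or exchanges them.
A setting of all the switches routes the inputs to the outputs by a permutation.

\begin{fact}[Pointwise switching networks \cite{Ana26}]\label{fact:network}
Let \(D\ge2\) and \(0<\eta,\delta<1\). Form the network consisting of the pairs
\((1,2),\dots,(D-1,D)\), followed by \(2\lceil CD\log(D/(\eta\delta))\rceil\)
independent uniformly random pairs, where \(C\) is a sufficiently large absolute
constant. With probability at least \(1-\delta\), every permutation is realized by
a fraction of the settings that lies between \(e^{-\eta}/D!\) and \(e^\eta/D!\).
\end{fact}

Fix \(0<\eta<1\) and take \(\delta=\eta\). Replace each vertex \(v\) of \(G\), of
degree \(D=2d\), by such a network. Attach the half-edges of \(v\) to the inputs.
Following \cite{GS12}, join output \(2k-1\) to output \(2k\) for \(k=1,\dots,d\).

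Let \(H\) be the resulting graph, whose vertices are the switches. At each switch,
forbid the pairing that matches its two input-side half-edges. Because of the
first \(D-1\) switches, every wire meets a switch and every gadget is connected. So
\(H\) is always a switch graph. It has \(n=O(m\log(2m/\eta))\) vertices and can be
built in \(O(n)\) time.

\begin{lemma}[Faithful expansion]\label{lem:expansion}
There is a map \(x\mapsto\tau(x)\) from states of \(H\) to transition systems of
\(G\), computable in \(O(n)\) time, with \(c(\tau(x))=c(x)\). With probability at
least \(1-\eta m\) over the networks, the following holds for every
\(q\in[0,1]\). The image of \(\mu_{H,q}\) is within total variation distance
\(2\eta m\) of \(\mu_{G,q}\), and
\[
  e^{-\eta m}\frac{Z_G(q)}{Z_G(1)}\le\frac{Z_H(q)}{Z_H(1)}
  \le e^{\eta m}\frac{Z_G(q)}{Z_G(1)}.
\]
\end{lemma}

\begin{proof}
Fix a setting of the gadget at \(v\). Its wire segments are partitioned into \(D\)
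routes from inputs to outputs. Joining the outputs in pairs turns these into \(d\)
trails from inputs to inputs, and leaves no closed trail inside the gadget. Let
\(\tau(x)\) pair the half-edges of \(v\) as these trails do. Contracting the trails
preserves the number of circuits.

Each of the \((D-1)!!\) pairings at \(v\) comes from exactly \(2^dd!\) permutations.
So if the network satisfies Fact~\ref{fact:network}, each pairing comes from a
fraction of the settings that is within a factor \(e^{\pm\eta}\) of
\(1/(D-1)!!\). Since \(|V|\le m\), this holds at all vertices with probability at
least \(1-\eta m\).

On that event, multiply over the vertices, and note that
\(Z_G(1)=\prod_v(\deg v-1)!!\). Every transition system of \(G\) is the image of a
fraction of the \(Z_H(1)=2^n\) states that is within a factor \(e^{\pm\eta m}\) of
\(1/Z_G(1)\). Weighting by \(q^{c-1}\) and summing gives the displayed bounds. It
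also shows that the image of \(\mu_{H,q}\) is pointwise at least
\(e^{-2\eta m}\mu_{G,q}\). The distance is therefore at most
\(1-e^{-2\eta m}\le2\eta m\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Build \(H\) with \(\eta=\eps/(8m)\). Sample \(x\) by Theorem~\ref{thm:switch} with
accuracy \(\eps/2\), and output \(\tau(x)\). The networks fail with probability at
most \(\eps/8\), and otherwise they contribute an error of at most \(\eps/4\). The
total error is less than \(\eps\). Since \(n=O(m\log(2m/\eps))\), the time is
\(O(m\polylog(m/\eps))\). If \(q=0\), then \(x\) always has one circuit, and so does
\(\tau(x)\).
\end{proof}

\section{Approximate Counting and a Conjecture}\label{sec:count}

Because the sampler works for every loop weight, we can anneal from \(q=1\), where
the partition function is known. The spectral gap bounds the number of stages.

\begin{lemma}[Variance of the circuit count]\label{lem:variance}
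For a switch graph with \(n\) vertices and \(0<q\le1\), we have
\(\Var_{\mu_{H,q}}(\nu)\le n/2\).
\end{lemma}

\begin{proof}
We have \(|\partial_i\nu|\le1\). Also \(Z_{\nu_i}\le Z_\nu\), since
\(q^{\nu_i(\sigma)}\) is the weight of one of the two extensions of \(\sigma\). By
Lemma~\ref{lem:derivative}, \(\cE_\nu(\nu,\nu)\le nZ_\nu\). Now use that the spectral
gap is at least \(2\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Build \(H\) with \(\eta=\eps/(10m)\), and put \(q'=\max\{q,\eps/(10n)\}\). By
Lemmas~\ref{lem:small} and~\ref{lem:expansion}, with probability at least \(9/10\)
the number
\[
  Z_G(1)\,\frac{Z_H(q')}{Z_H(1)}
\]
is within a factor \(e^{\pm\eps/5}\) of \(Z_G(q)\). Since \(Z_G(1)\) is explicit, it
suffices to estimate the ratio within a factor \(1\pm\eps/10\) with probability at
least \(9/10\). We may assume \(q'<1\).

Put \(\Lambda(\beta)=\log Z_H(e^{-\beta})\). Its second derivative is the variance of
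\(\nu\), so \(\Lambda''\le n/2\) on \([0,\infty)\). Let
\[
  k=\bigl\lceil\sqrt n\log(1/q')\bigr\rceil,
  \qquad
  \Delta=\frac{\log(1/q')}k\le\frac1{\sqrt n}.
\]
For \(0\le r<k\), put \(\beta_r=r\Delta\), and let \(Y_r=e^{-\Delta\nu(x)}\) with \(x\)
drawn at loop weight \(e^{-\beta_r}\). Then
\[
  \E Y_r=e^{\Lambda(\beta_r+\Delta)-\Lambda(\beta_r)},
  \qquad
  \frac{\E Y_r^2}{(\E Y_r)^2}
  =e^{\Lambda(\beta_r+2\Delta)-2\Lambda(\beta_r+\Delta)+\Lambda(\beta_r)}
  \le e^{n\Delta^2/2}<2 .
\]
Average \(s\) independent copies of each \(Y_r\) and multiply the \(k\) averages. The
product has mean \(Z_H(q')/Z_H(1)\) and relative variance at most \((1+1/s)^k-1\). By
Chebyshev's inequality, some \(s=O(k/\eps^2)\) gives the required accuracy with
probability at least \(19/20\).

Generate the \(sk\) samples by Theorem~\ref{thm:switch}, each with error
\(1/(20sk)\). This changes the success probability by at most \(1/20\). Since
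\(sk=O(n\eps^{-2}\log^2(2n/\eps))\), the total time is
\(O(m^2\eps^{-2}\polylog(m/\eps))\).
\end{proof}

Our walk passes through states with several circuits, and most of the logarithmic
factors in the running time are spent on choosing repairs. Kotzig's chain avoids
such states. In a \(4\)-regular graph, it picks a uniformly random vertex and, with
probability \(1/2\), reverses the part of the tour between its two visits. One step
costs \(O(\log n)\) with a balanced tree. Theorem~\ref{thm:mixing} does not apply to
this chain, because the lowering identity needs repairs to occur at rate \(1/q\).
The following statement would give a simpler nearly linear sampler in degree four.

\begin{conjecture}[Nearly linear mixing of reversals]
On every connected \(4\)-regular multigraph with \(n\) vertices, Kotzig's chain mixes
in \(O(n\polylog n)\) steps from every starting tour.
\end{conjecture}

\begin{thebibliography}{99}

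\bibitem{Ana26}
N. Anari.
Sampling directed Eulerian tours in \(\widetilde O(m^{3/2})\) time.
arXiv:2605.29566, 2026.

\bibitem{ALOV24}
N. Anari, K. Liu, S. Oveis Gharan, and C. Vinzant.
Log-concave polynomials II: High-dimensional walks and an FPRAS for counting
bases of a matroid.
\emph{Ann. of Math.} 199:259--299, 2024.

\bibitem{ALOVV21}
N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, and T.-D. Vuong.
Log-concave polynomials IV: Approximate exchange, tight mixing times, and
near-optimal sampling of forests.
In \emph{STOC}, 408--420, 2021.

\bibitem{BE85}
D. Bakry and M. \'Emery.
Diffusions hypercontractives.
In \emph{S\'eminaire de Probabilit\'es XIX}, 177--206, 1985.

\bibitem{Bou97}
A. Bouchet.
Multimatroids I. Coverings by independent sets.
\emph{SIAM J. Discrete Math.} 10:626--646, 1997.

\bibitem{BCDP06}
A.-S. Boudou, P. Caputo, P. Dai Pra, and G. Posta.
Spectral gap estimates for interacting particle systems via a Bochner-type
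identity.
\emph{J. Funct. Anal.} 232:222--258, 2006.

\bibitem{BH20}
P. Br\"and\'en and J. Huh.
Lorentzian polynomials.
\emph{Ann. of Math.} 192:821--891, 2020.

\bibitem{BW05}
G. Brightwell and P. Winkler.
Counting Eulerian circuits is \#P-complete.
In \emph{ALENEX/ANALCO}, 259--262, 2005.

\bibitem{CCM12}
P. Chebolu, M. Cryan, and R. Martin.
Exact counting of Euler tours for generalized series-parallel graphs.
\emph{J. Discrete Algorithms} 10:110--122, 2012.

\bibitem{CL26}
X. Chen and K. Liu.
An FPRAS for counting common bases of two matroids.
arXiv:2610.06724, 2026.

\bibitem{DSC96}
P. Diaconis and L. Saloff-Coste.
Logarithmic Sobolev inequalities for finite Markov chains.
\emph{Ann. Appl. Probab.} 6:695--750, 1996.

\bibitem{GS12}
Q. Ge and D. \v Stefankovi\v c.
The complexity of counting Eulerian tours in 4-regular graphs.
\emph{Algorithmica} 63:588--601, 2012.

\bibitem{GJM26}
A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, and L. Schiller.
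A simple proof of rapid mixing on random regular graphs beyond uniqueness.
arXiv:2606.27545, 2026.

\bibitem{HK99}
M. R. Henzinger and V. King.
Randomized fully dynamic graph algorithms with polylogarithmic time per operation.
\emph{J. ACM} 46:502--516, 1999.

\bibitem{JVV86}
M. Jerrum, L. Valiant, and V. Vazirani.
Random generation of combinatorial structures from a uniform distribution.
\emph{Theoret. Comput. Sci.} 43:169--188, 1986.

\bibitem{KKM13}
B. Kapron, V. King, and B. Mountjoy.
Dynamic graph connectivity in polylogarithmic worst case time.
In \emph{SODA}, 1131--1142, 2013.

\bibitem{Kot68}
A. Kotzig.
Eulerian lines in finite 4-valent graphs and their transformations.
In \emph{Theory of Graphs (Tihany, 1966)}, 219--230, 1968.

\bibitem{MY26}
T. Miao and Y. Yin.
Sampling matchings in near-linear time.
arXiv:2609.21936, 2026.

\bibitem{OAI26}
OpenAI.
Approximate counting of common bases of two matroids.
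Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{Rot81}
O. S. Rothaus.
Diffusion on compact Riemannian manifolds and logarithmic Sobolev inequalities.
\emph{J. Funct. Anal.} 42:102--109, 1981.

\bibitem{Rot86}
O. S. Rothaus.
Hypercontractivity and the Bakry--Emery criterion for compact Lie groups.
\emph{J. Funct. Anal.} 65:358--367, 1986.

\bibitem{SY25}
J. Salez and P. Youssef.
Intrinsic regularity in the discrete log-Sobolev inequalities.
Preprint, 2025.

\bibitem{SC97}
L. Saloff-Coste.
Lectures on finite Markov chains.
In \emph{Lecture Notes in Mathematics} 1665, 301--413. Springer, 1997.

\bibitem{SVV09}
D. \v Stefankovi\v c, S. Vempala, and E. Vigoda.
Adaptive simulated annealing: A near-optimal connection between sampling and
counting.
\emph{J. ACM} 56(3), 2009.

\bibitem{TV01}
P. Tetali and S. Vempala.
Random sampling of Euler tours.
\emph{Algorithmica} 30:376--385, 2001.

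\bibitem{Tra15}
L. Traldi.
The transition matroid of a 4-regular graph: An introduction.
\emph{European J. Combin.} 50:180--207, 2015.

\bibitem{Whi26}
W. Whistler.
Counting spanning quasi-trees of ribbon graphs: determinants and \#P-completeness.
arXiv:2607.19713, 2026.

\end{thebibliography}

\end{document}
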